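\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,a4wide}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bzero}{\boldsymbol{0}}
\newcommand{\Hm}[1]{\mathcal{H}^{#1}_{\mathrm{mix}}(\T^d)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\title{Explicit rank-1 lattices for the integration and approximation of multivariate periodic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

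\begin{document}
\maketitle

\begin{abstract}
We study the choice of generating vectors for single and multiple rank-1 lattices. In dimension $d\ge3$, lattices with the optimal main rate of convergence are usually found by a search or by a random draw. We give a closed formula. For $M=2^n$ and the smallest odd integer $D\ge d$, let $a$ be the $D$-th root of $1+2^\tau$ modulo $M$, where $\tau$ is of order $\sqrt n$. We prove that the lattice generated by $(1,a,\dots,a^{d-1})$ has Zaremba index at least $M\,2^{-9d\sqrt{\log d\,\log M}}$. The main exponent $1$ is best possible, while the explicit constructions of Hua and Wang reach $\frac12+\frac1{2(d-1)}$. This yields explicit lattice rules with the optimal main rate in every dimension and for every smoothness. It also yields explicit multiple rank-1 lattices on which the sampling operator of K\"ammerer and Volkmer attains the optimal main rates, without the offset $1/2$. Finally, we show that the classical existence bound $M/\log^{d-1}M$ for the Zaremba index can be reached deterministically in time polynomial in $\log M$.
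\end{abstract}

\section{Introduction}

Rank-1 lattices
\[
\Lambda(\bz,M):=\Big\{\frac jM\bz \bmod \boldsymbol 1\colon j=0,\dots,M-1\Big\}\subset\T^d,
\qquad \bz\in\Z^d,\ M\in\N,
\]
are among the simplest sets of nodes for periodic functions of many variables. The mean of a function over such a set approximates its integral, and a single one-dimensional fast Fourier transform (FFT) approximates many of its Fourier coefficients at once, see \cite{Ni92,DKP22}. The accuracy of both procedures is governed by the \emph{Zaremba index}
\[
\rho(\bz,M):=\min\{\omega(\bh)\colon \bh\in\Z^d\setminus\{\bzero\},\ \bh\cdot\bz\equiv0 \pmod M\},
\quad \omega(\bh):=\prod_{j=1}^d\max(1,|h_j|).
\]
One always has $\rho(\bz,M)\le M$, and a lattice is good if its index comes close to this bound.

Good lattices have been known to exist since the work of Korobov \cite{Ko59}, Bakhvalov \cite{Bak59} and Hlawka \cite{Hl62}. An averaging argument gives vectors with $\rho(\bz,M)\gtrsim M/\log^{d-1}M$, see \cite{Za74}, but it does not identify them. For $d=2$, the Fibonacci lattices are explicit and optimal. For $d\ge3$, the explicit construction of good lattices is a long-standing problem, cf.\ \cite[Chapter~5]{Ni92} and \cite{DKP22}. Hua and Wang \cite{HW81} used algebraic number fields to construct lattices with discrepancy $\mathcal O(M^{-1/2-1/(2d-2)+\varepsilon})$. This is the best exponent for a closed formula that we know of, and it tends to $1/2$ as $d$ grows. Frolov's lattices \cite{Fr76} are explicit and optimal for integration, but they are not subgroups of the torus. Generating vectors are therefore either drawn at random or computed by component-by-component and digit-by-digit searches \cite{SR02,NC06,EKNO21}, which need at least $M$ operations.

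The same difficulty arises in approximation. A single rank-1 lattice attains only half of the optimal main rate \cite{BKUV17}. K\"ammerer and Volkmer \cite{KV19} analyzed an FFT-based sampling operator on unions of rank-1 lattices, generated by the randomized method of \cite{Kae19}. Their $L_2$ estimate misses the optimal main rate by slightly more than $1/2$, and they conjectured that this offset is unnecessary. Later work includes a deterministic search for multiple lattices \cite{GIKV21}, estimates in weighted spaces \cite{CG26}, and optimal main rates for subsampled lattices \cite{BGKS25} and, in several error settings, for lattices with multiple shifts \cite{CDG25,DD26}. To our knowledge, all of these near-optimal lattice methods involve a search or a random choice.

The main contribution of this paper is a formula for good generating vectors. All logarithms denoted by $\log$ are binary. Let $d\ge2$ and $M=2^n$, and let $D$ be the smallest odd integer with $D\ge d$. Choose $\bar D\in\N$ with $D\bar D\equiv1\pmod M$ and put
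\begin{equation}\label{eq:formula}
\tau:=\big\lceil\sqrt{8n\log d}\,\big\rceil,\qquad
a:=(1+2^\tau)^{\bar D}\bmod M,\qquad
\bz:=(1,a,\dots,a^{d-1}).
\end{equation}
For $d=3$, the number $a$ is simply the cube root of $1+2^\tau$ modulo $2^n$. Corollary~\ref{cor:dyadic} states that
\begin{equation}\label{eq:main}
\rho(\bz,M)\ \ge\ M\cdot2^{-9d\sqrt{\log d\,\log M}}.
\end{equation}
Thus $\rho(\bz,M)=M^{1-o(1)}$ in every fixed dimension, with fully explicit constants. The remaining gap to the existence bound can be closed by a short computation. Theorem~\ref{thm:algo} reaches that bound deterministically in $(\log M)^{\mathcal O(1)}$ bit operations. Table~\ref{tab:overview} compares these results with the classical ones.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
construction & Zaremba index at least & cost\\
\midrule
averaging, exhaustive search \cite{Za74} & $cM/\log^{d-1}M$ & at least $M$\\
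algebraic number fields \cite{HW81} & $c_\varepsilon M^{\frac12+\frac1{2(d-1)}-\varepsilon}$ & closed formula\\
\midrule
Corollary~\ref{cor:dyadic} & $M\,2^{-C\sqrt{\log M}}$ & closed formula\\
Theorem~\ref{thm:algo} & $cM/\log^{d-1}M$ & $(\log M)^{C}$\\
\bottomrule
\end{tabular}
\caption{Deterministic constructions of rank-1 lattices in fixed dimension $d\ge3$. The constants depend on $d$.}\label{tab:overview}
\end{table}

For functions of dominating mixed smoothness $\beta>1/2$, the bound \eqref{eq:main} gives explicit lattice rules with integration error $M^{-\beta+o(1)}$, see Corollary~\ref{cor:int}. It also gives explicit multiple rank-1 lattices with $M$ nodes on which the operator of \cite{KV19} has $L_2$ error $M^{-\beta+o(1)}$, see Corollary~\ref{cor:approx}. If the nodes need not form lattices, the sharp order of the $L_2$ error is known \cite{DKU23}, and explicit algorithms attaining it were found recently \cite{KNU26,Du26}. Our concern is the lattices themselves.

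The proof of \eqref{eq:main} belongs to the hypergeometric method of Diophantine approximation. Behind our auxiliary lattice points lie the Hermite--Pad\'e approximations to binomial functions, which go back to Mahler \cite{Ma31,Ma68} and were developed by Baker \cite{Ba67} and Chudnovsky \cite{Ch83}. The use of unequal degrees to bound a product of coefficients from below is an idea of Baker \cite{Ba65}. We apply these ideas to a congruence and let the algebraic number vary with the modulus. The argument is presented in an elementary form that needs none of the cited results.

Section~\ref{sec:pre} fixes the notation and recalls the sampling operator. In Section~\ref{sec:single} we prove the two results on single lattices and estimate integration errors. Section~\ref{sec:multiple} contains the construction of multiple lattices, the estimates of the sampling errors, and remarks on the limits of the method.

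\section{Prerequisites}\label{sec:pre}

\subsection{Function spaces and frequency index sets}

For $\beta\ge0$, the space $\Hm\beta$ consists of all $f\in L_2(\T^d)$ whose Fourier coefficients satisfy
\[
\|f|\Hm\beta\|:=\Big(\sum_{\bk\in\Z^d}\omega(\bk)^{2\beta}|\hat f_{\bk}|^2\Big)^{1/2}<\infty .
\]
In particular, $\Hm0=L_2(\T^d)$. For $\beta>1/2$ the Fourier series converges absolutely, and we identify $f$ with its sum. Our frequency index sets are the hyperbolic crosses
\[
I_N:=\{\bk\in\Z^d\colon\omega(\bk)\le N\},\qquad N\in\N .
\]
The symbol $\lesssim$ hides positive constants that may depend on the dimension, the smoothness parameters and a fixed accuracy parameter $\varepsilon$, but not on the sizes of lattices or index sets.

\subsection{Single rank-1 lattices}

The dual lattice of $\Lambda(\bz,M)$ is $\Lambda(\bz,M)^\perp:=\{\bh\in\Z^d\colon\bh\cdot\bz\equiv0\pmod M\}$. If the Fourier series of $f$ converges absolutely, we have the aliasing formula
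\begin{equation}\label{eq:alias}
\hat f^{\Lambda(\bz,M)}_{\bk}:=\frac1M\sum_{j=0}^{M-1}f\Big(\frac jM\bz\Big)\mathrm e^{-2\pi\mathrm i j\bk\cdot\bz/M}
=\sum_{\bh\in\Lambda(\bz,M)^\perp}\hat f_{\bk+\bh}.
\end{equation}
The case $\bk=\bzero$ is the lattice rule. The following standard estimate connects \eqref{eq:alias} with the Zaremba index. We include the proof because we need it for arbitrary cosets.

\begin{lemma}\label{lem:coset}
Let $d\ge1$, $\beta>1/2$, $N\ge1$ and $\rho:=\rho(\bz,M)$. Every coset $\Gamma\subset\Z^d$ of $\Lambda(\bz,M)^\perp$ satisfies
\[
\sum_{\bk\in\Gamma,\ \omega(\bk)\ge N}\omega(\bk)^{-2\beta}\lesssim \max(1,N/\rho)\,N^{-2\beta}(\log 2N)^{d-1}.
\]
\end{lemma}

\begin{proof}
For $\nu_1,\dots,\nu_d\in\N_0$ with sum $\lambda$, consider the block of all $\bk$ with $2^{\nu_j}\le\max(1,|k_j|)<2^{\nu_j+1}$ for every $j$. On this block, $2^\lambda\le\omega(\bk)<2^{\lambda+d}$.

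Choose integers $0\le\nu_j'\le\nu_j$ with sum $\lambda':=\min(\lambda,\lfloor\log\rho\rfloor)$. The block is covered by $4^d2^{\lambda-\lambda'}$ boxes whose $j$-th side consists of $2^{\nu'_j}$ consecutive integers. Two distinct points of one box differ by a vector $\bh$ with $\omega(\bh)<2^{\lambda'}\le\rho$. Hence each box contains at most one point of $\Gamma$, and the block contains at most $4^d\max(1,2^{\lambda+1}/\rho)$ such points.

Only blocks with $2^{\lambda+d}>N$ contribute, and there are at most $(\lambda+1)^{d-1}$ blocks for each $\lambda$. Up to a constant factor, the sum is therefore at most
\[
\frac{\max(1,N/\rho)}{N}\sum_{\lambda\ge0,\ 2^{\lambda+d}>N}(\lambda+1)^{d-1}2^{\lambda(1-2\beta)} .
\]
Since $2\beta>1$, the assertion follows.
\end{proof}

\subsection{Reconstructing multiple rank-1 lattices}

A multiple rank-1 lattice $\Lambda$ is a union of lattices $\Lambda_\ell=\Lambda(\bz_\ell,M_\ell)$, $\ell=1,\dots,L$. For a finite set $I\subset\Z^d$, put
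\[
I^{(\ell)}:=\{\bk\in I\colon(\bk+\Lambda_\ell^\perp)\cap I=\{\bk\}\}.
\]
Following \cite{Kae19,KV19}, we say that $\Lambda$ has the \emph{reconstruction property} for $I$ if
\begin{equation}\label{eq:reco}
I^{(1)}\cup\dots\cup I^{(L)}=I .
\end{equation}
In this case, let $\hat f^\Lambda_{\bk}$ be the arithmetic mean of the values $\hat f^{\Lambda_\ell}_{\bk}$ over all $\ell$ with $\bk\in I^{(\ell)}$. The sampling operator of \cite{KV19} is
\[
S_I^\Lambda f:=\sum_{\bk\in I}\hat f^\Lambda_{\bk}\,\mathrm e^{2\pi\mathrm i\bk\cdot\circ}.
\]
It uses at most $M:=M_1+\dots+M_L$ function values. With one FFT per lattice, it is computed in $\mathcal O\big(M\log M+L|I|(d+\log|I|)\big)$ operations.

\section{Explicit single rank-1 lattices and error estimates}\label{sec:single}

\subsection{A closed formula}

In this subsection, let $D\ge d\ge2$, $b\ge2$ and $m\ge1$ be integers with $\gcd(b,D)=1$. We put $c:=b+1$ and fix an integer $a$ with
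\begin{equation}\label{eq:a}
a\equiv1\pmod b,\qquad a^D\equiv c\pmod{b^m},\qquad \bz:=(1,a,\dots,a^{d-1}).
\end{equation}
The residues modulo $b^m$ that are congruent to $1$ modulo $b$ form a multiplicative group of order $b^{m-1}$. Hence $a=c^{\bar D}$ satisfies \eqref{eq:a} whenever $D\bar D\equiv1\pmod{b^m}$.

To exclude a short dual vector $\bh$, we will exhibit a point $\bx$ such that $\bh\cdot\bx$ is an integer and $0<|\bh\cdot\bx|<1$. Our points have the values of a polynomial as their ``digits'' in base $c$. For $G\in\R[X]$ we define
\[
x_j(G):=\sum_{l=0}^\infty G(j+Dl)\,c^{-l-1},\quad j\in\Z,\qquad \bx(G):=(x_1(G),\dots,x_d(G)).
\]
These series converge absolutely and are linear in $G$. Telescoping gives, for every polynomial $F$,
\begin{equation}\label{eq:tele}
x_j\big(cF-F(\circ+D)\big)=c\,x_j(F)-x_{j+D}(F)=F(j).
\end{equation}
We call $G$ integer-valued if $G(\Z)\subset\Z$.

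\begin{lemma}\label{lem:points}
Let $G$ be an integer-valued polynomial of degree less than $m$. Then $\bh\cdot\bx(G)\in\Z$ for all $\bh\in\Lambda(\bz,b^m)^\perp$.
\end{lemma}

\begin{proof}
Let $\mathfrak J\subset\Z[X]$ be the ideal generated by $(X-1)^m$ and $X^D-c$. Let $\mathfrak K$ be the kernel of the evaluation map $\Z[X]\to\Z/b^m\Z$, $X\mapsto a$. The ideal $\mathfrak K$ has index $b^m$, and it contains $\mathfrak J$ by \eqref{eq:a}.

The group $\Z[X]/((X-1)^m)$ is free with basis $(X-1)^i$, $0\le i<m$. In this basis, multiplication by $X^D-c$ is triangular, and all diagonal entries equal $1-c=-b$. Thus $\mathfrak J$ also has index $b^m$, and so $\mathfrak J=\mathfrak K$.

Now let $\xi:=(x_j(G))_{j\in\Z}$, and let $S$ be the shift $(S\xi)_j=\xi_{j+1}$. The $m$-th difference of $G$ vanishes, so $(S-1)^m\xi=0$. By \eqref{eq:tele}, $(S^D-c)\xi=(-G(j))_{j\in\Z}$ is a sequence of integers. Consequently, $P(S)\xi$ is a sequence of integers for every $P\in\mathfrak J$.

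If $\bh$ is a dual vector, then $P:=\sum_{j=1}^dh_jX^{j-1}$ lies in $\mathfrak K=\mathfrak J$. Hence $\bh\cdot\bx(G)=(P(S)\xi)_1$ is an integer.
\end{proof}

\begin{example}
Let $d=D=3$, $b=10$ and $m=2$. Since $71^3=357\,911\equiv11\pmod{100}$, we may take $a=71$, so that $\bz\equiv(1,71,41)$. For $G(X)=X$ we find $x_j(G)=j/10+3/100$. Indeed, $\bx(G)=(0.13,0.23,0.33)$ is the lattice point $\frac{13}{100}\bz\bmod\boldsymbol1$.
\end{example}

Since $d\le D$, the numbers $j+Dl$ with $1\le j\le d$ and $l\ge0$ are pairwise distinct. We can therefore prescribe, separately for each coordinate, how many leading digits vanish. Let $u\subset\{1,\dots,d\}$ have $s\ge1$ elements, and let $\nu_j\in\N_0$ for $j\in u$. We define
\begin{equation}\label{eq:Gi}
G_i(X):=\binom Xi\prod_{j\in u}\Bigg(\frac{D^{\nu_j}}{\nu_j!}\prod_{l=0}^{\nu_j-1}(X-j-Dl)\Bigg),\qquad i=0,\dots,s-1 .
\end{equation}

\begin{lemma}\label{lem:test}
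Assume that $\sum_{j\in u}(\nu_j+1)\le m$. Then the following hold.
\begin{enumerate}
\item[(i)] Each $G_i$ is integer-valued and has degree less than $m$.
\item[(ii)] For all $i$ and all $j\in u$, we have $|x_j(G_i)|\le 6\,(12sD^2)^{m-1}\,c^{-\nu_j-1}$.
\item[(iii)] For every $\bh\in\Z^d\setminus\{\bzero\}$ with support in $u$, there is an index $i$ with $\bh\cdot\bx(G_i)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The degree of $G_i$ is $i+\sum_{j\in u}\nu_j\le m-1$. It remains to show that $\nu!$ divides $D^\nu\prod_{l=0}^{\nu-1}(y-Dl)$ for all $y\in\Z$ and $\nu\in\N_0$.

Let $p^v$ be a prime power dividing $\nu!$. If $p$ divides $D$, then $p^v$ divides $D^\nu$, because $v\le\nu$. Otherwise, choose $D'$ with $DD'\equiv1\pmod{p^v}$. Then
\[
\prod_{l=0}^{\nu-1}(y-Dl)\equiv D^\nu\prod_{l=0}^{\nu-1}(yD'-l)\equiv0\pmod{p^v},
\]
since a product of $\nu$ consecutive integers is divisible by $\nu!$.

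(ii) We evaluate \eqref{eq:Gi} at $X=j+Dl$ with $j\in u$ and $l\ge0$. Each linear factor $X-j'-Dl'$ has modulus at most $D(1+\max(l,l'))\le D(l+m)$. Moreover, $0\le\binom Xi\le (D(l+m))^i/i!$. This gives
\[
|G_i(j+Dl)|\le D^{2(m-1)}\,\frac{(l+m)^i}{i!}\prod_{j'\in u}\frac{(l+m)^{\nu_{j'}}}{\nu_{j'}!}.
\]
To each of the $s+1$ fractions we apply the inequality $y^k/k!\le\theta^{-k}\mathrm e^{\theta y}$ with $\theta:=(\ln2)/(s+1)$. As $1\le1/\theta\le3s$, we obtain
\[
|G_i(j+Dl)|\le(3sD^2)^{m-1}\,2^{l+m}.
\]
By construction, $G_i(j+Dl)=0$ for $0\le l<\nu_j$. Using $c\ge3$ and $\nu_j\le m-1$, we conclude that
\begin{align*}
|x_j(G_i)|&\le(3sD^2)^{m-1}2^m\sum_{l\ge\nu_j}2^lc^{-l-1}\\
&\le3\,(3sD^2)^{m-1}2^{m+\nu_j}c^{-\nu_j-1}
\le6\,(12sD^2)^{m-1}c^{-\nu_j-1}.
\end{align*}

(iii) By Lagrange interpolation, there is a polynomial $F$ of degree less than $\sum_{j\in u}(\nu_j+1)$ with
\[
F(j+Dl)=h_jc^l\qquad\text{for } j\in u,\ 0\le l\le\nu_j .
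\]
The polynomial $G:=cF-F(\circ+D)$ vanishes at $j+Dl$ for all $j\in u$ and $0\le l<\nu_j$. Hence $G$ is the product of $G_0$ and a polynomial of degree less than $s$. In other words, $G$ is a linear combination of $G_0,\dots,G_{s-1}$. On the other hand, \eqref{eq:tele} gives
\[
\bh\cdot\bx(G)=\sum_{j\in u}h_jF(j)=\sum_{j\in u}h_j^2>0 .
\]
So the numbers $\bh\cdot\bx(G_i)$ cannot all vanish.
\end{proof}

We now combine the two lemmas.

\begin{theorem}\label{thm:main}
Let $\bz$ be given by \eqref{eq:a}. Every $\bh\in\Lambda(\bz,b^m)^\perp$ with exactly $s\ge1$ nonzero components satisfies
\[
\omega(\bh)\ \ge\ (b+1)^{m+1-s}\,(12sD^2)^{-sm}.
\]
\end{theorem}

\begin{proof}
Let $u$ be the support of $\bh$ and put $T:=(12sD^2)^m$. For $j\in u$, define $\nu_j\in\N_0$ by
\[
c^{\nu_j}\le T|h_j|<c^{\nu_j+1}.
\]
Suppose that $\sum_{j\in u}(\nu_j+1)\le m$. By Lemma~\ref{lem:points} and parts (i) and (iii) of Lemma~\ref{lem:test}, there is an index $i$ for which $\bh\cdot\bx(G_i)$ is a nonzero integer. But part (ii) gives
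\[
|\bh\cdot\bx(G_i)|\le6\,(12sD^2)^{m-1}\sum_{j\in u}|h_j|c^{-\nu_j-1}<\frac{6s\,(12sD^2)^{m-1}}{T}<1,
\]
which is a contradiction. Hence $\sum_{j\in u}\nu_j\ge m+1-s$, and
\[
T^s\omega(\bh)=\prod_{j\in u}T|h_j|\ge c^{m+1-s}. \qedhere
\]
\end{proof}

Compared with the lattice size $b^m$, the theorem loses a factor $(b+1)^{s-1}$ and a factor that is exponential in $m$. Balancing the two leads to \eqref{eq:formula}.

\begin{corollary}\label{cor:dyadic}
Let $d\ge2$, $n\ge1$ and $M=2^n$, and let $\bz$ be given by \eqref{eq:formula}. Every $\bh\in\Lambda(\bz,M)^\perp$ with exactly $s\ge1$ nonzero components satisfies
\begin{equation}\label{eq:support}
\omega(\bh)\ge M\cdot2^{-9s\sqrt{\log d\,\log M}} .
\end{equation}
In particular, \eqref{eq:main} holds. If the value of $\tau$ in \eqref{eq:formula} is replaced by an arbitrary $\tau\in\N$, then
\begin{equation}\label{eq:ext}
\omega(\bh)\ge M\,\big(2^{\tau+1}d^{\,8n/\tau}\big)^{-s}.
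\end{equation}
\end{corollary}

\begin{proof}
We first prove \eqref{eq:ext}. It is trivial for $\tau>n$. Otherwise, put $b:=2^\tau$ and $m:=\lfloor n/\tau\rfloor\ge1$. Then $b^m$ divides $M$, the number $a$ satisfies \eqref{eq:a}, and $\Lambda(\bz,M)^\perp\subset\Lambda(\bz,b^m)^\perp$. Furthermore,
\[
(b+1)^{m+1}>M,\qquad b+1\le2^{\tau+1},\qquad 12sD^2\le12d(d+1)^2\le d^8 .
\]
Hence Theorem~\ref{thm:main} implies \eqref{eq:ext}.

Now let $y:=\sqrt{8n\log d}>2$ and $\tau=\lceil y\rceil$. Then
\[
\log\big(2^{\tau+1}d^{\,8n/\tau}\big)=\tau+1+\frac{y^2}{\tau}\le2y+2\le3y\le9\sqrt{n\log d},
\]
which proves \eqref{eq:support}.
\end{proof}

\begin{remark}
For fixed $\tau$, the numbers $a$ are the truncations of a single $2$-adic integer, the $D$-th root of $1+2^\tau$. The lattices are then nested, and \eqref{eq:ext} gives
\[
\rho(\bz,M)\ge2^{-d(\tau+1)}M^{1-8d(\log d)/\tau}\qquad\text{for all } M=2^n .
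\]
So for every $\varepsilon>0$ we obtain an explicit extensible lattice with exponent $1-\varepsilon$. The existence of good extensible lattices was shown by averaging in \cite{HN03}. For generating vectors made of algebraic $p$-adic integers that are linearly independent over $\mathbb Q$, a bound $C_\varepsilon M^{1-\varepsilon}$ can also be deduced from Schlickewei's $p$-adic subspace theorem \cite{Sch76}. The constant $C_\varepsilon$ is then ineffective, so that argument certifies no individual lattice. We do not use it here.
\end{remark}

\subsection{Construction in polylogarithmic time}

The next result removes the factor $2^{-C\sqrt{\log M}}$ at the price of a short computation. As in the digit-by-digit constructions that go back to Korobov, see \cite{EKNO21}, we fix the binary digits of $\bz$ one after another. The difference is that we evaluate the selection criterion without running through nodes or frequencies. For this we use Barvinok's theorem \cite{Bar94}: in fixed dimension, the number of integer points in a rational polytope can be computed in time polynomial in the bit length of its description.

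\begin{theorem}\label{thm:algo}
For every fixed $d\ge2$ there is a deterministic algorithm that, given $n\in\N$, uses $n^{\mathcal O(1)}$ bit operations to compute $\bz\in\Z^d$ with
\[
\rho(\bz,2^n)\ \ge\ \frac{2^n}{4\cdot3^d\,(n+1)^{d-1}} .
\]
The exponent in the running time depends on $d$.
\end{theorem}

\begin{proof}
Let $\lambda$ be the largest integer for which $2^\lambda$ does not exceed the claimed bound. If $\lambda<0$, any vector will do. So assume $0\le\lambda\le n$ and put
\[
E:=\Big\{\bh\in\Z^d\setminus\{\bzero\}\colon\sum_{j=1}^d\lfloor\log\max(1,|h_j|)\rfloor\le\lambda\Big\}.
\]
Nonzero vectors outside $E$ satisfy $\omega(\bh)\ge2^{\lambda+1}$. It therefore suffices to find $\bz$ whose dual lattice misses $E$. For $\bh\in E$, let $v(h)\le\lambda$ be the largest integer $v$ with $\bh\in2^v\Z^d$.

Let $\bz$ be uniformly distributed on $\{0,\dots,2^n-1\}^d$. For $0\le i\le n$ and $\by\in\{0,\dots,2^i-1\}^d$, let $\Phi_i(\by)$ be the expected number of dual vectors in $E$, given that $\bz\equiv\by\pmod{2^i}$. Under this condition, $\bh\cdot(\bz-\by)$ is uniformly distributed on the multiples of $2^{\min(n,i+v(h))}$ modulo $2^n$. Hence, with $\mu_v:=\min(n,i+v)$,
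\begin{equation}\label{eq:Phi}
\Phi_i(\by)=\sum_{v=0}^\lambda2^{\mu_v-n}\,\big|\{\bh\in E\cap(2^v\Z^d\setminus2^{v+1}\Z^d)\colon\bh\cdot\by\equiv0 \pmod{2^{\mu_v}}\}\big| .
\end{equation}

We first bound $\Phi_0$. At most $2^{s+\kappa}(\kappa+1)^{s-1}$ vectors $\bh'\in(\Z\setminus\{0\})^s$ satisfy $\sum_j\lfloor\log|h'_j|\rfloor=\kappa$. Summing over $\kappa\le\lambda-sv$ shows that at most $2^{s+1+\lambda-sv}(n+1)^{s-1}$ vectors in $E\cap2^v\Z^d$ have a given support of size $s$. Therefore
\[
\Phi_0(\bzero)\le2^{\lambda-n}\sum_{s=1}^d\binom ds2^{s+1}(n+1)^{s-1}\sum_{v=0}^n2^{-(s-1)v}
\le4(3^d-1)\,2^{\lambda-n}(n+1)^{d-1}<1 .
\]
Here the inner sum equals $n+1$ for $s=1$ and is at most $2$ for $s\ge2$.

The value $\Phi_i(\by)$ is the mean of the $2^d$ values $\Phi_{i+1}(\by+2^i\bw)$, $\bw\in\{0,1\}^d$. In each step we pass to the smallest of them. After $n$ steps we have a vector $\bz$ with $\Phi_n(\bz)<1$. Since $\Phi_n(\bz)$ is the number of dual vectors in $E$, it is zero.

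It remains to evaluate \eqref{eq:Phi}. The set $E\cup\{\bzero\}$ is a disjoint union of at most $2^d(n+1)^d$ integer boxes. Thus each cardinality in \eqref{eq:Phi} is a signed sum of polynomially many terms of the form
\[
\big|\{(\bh',t)\in\Z^{d+1}\colon 2^{v'}\bh'\text{ lies in a given box and } 2^{v'}\bh'\cdot\by=2^{\mu_v}t\}\big|,\qquad v'\in\{v,v+1\}.
\]
Each term counts the integer points of a rational polytope in $\R^{d+1}$ whose description has $\mathcal O(n)$ bits. Barvinok's theorem completes the proof.
\end{proof}

\subsection{Integration errors}

Because \eqref{eq:support} depends on the number of nonzero components, we also obtain estimates in high dimension for functions of low superposition order.

\begin{corollary}\label{cor:int}
Let $\beta>1/2$, $1\le s\le d$ and $M=2^n$, and let $\bz$ be given by \eqref{eq:formula}. Suppose that $f\in\Hm\beta$ and that $\hat f_{\bk}=0$ whenever $\bk$ has more than $s$ nonzero components. Then
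\[
\Big|\int_{\T^d}f(\bx)\,\mathrm d\bx-\frac1M\sum_{j=0}^{M-1}f\Big(\frac jM\bz\Big)\Big|
\le C\,d^{s/2}\,\frac{2^{9\beta s\sqrt{\log d\,\log M}}\,(\log2M)^{\frac{s-1}2}}{M^{\beta}}\,\|f|\Hm\beta\|,
\]
where $C$ depends only on $s$ and $\beta$.
\end{corollary}

\begin{proof}
By \eqref{eq:alias} and the Cauchy--Schwarz inequality, the squared error is at most
\[
\|f|\Hm\beta\|^2\sum_{|u|=s}\ \sum_{\bh}\omega(\bh)^{-2\beta},
\]
where the inner sum runs over the nonzero dual vectors with support in $u$. These are the nonzero dual vectors of the $s$-dimensional lattice generated by $(z_j)_{j\in u}$. Its Zaremba index $\rho_u\le M$ is bounded from below by the right-hand side of \eqref{eq:support}. We apply Lemma~\ref{lem:coset} in dimension $s$ with $N=\rho_u$ and sum over the at most $d^s$ sets $u$.
\end{proof}

For $s=d$ there is no restriction on $f$, and the error is $M^{-\beta+o(1)}$. The main rate $\beta$ cannot be improved even for $d=1$, and the same lattice serves all $\beta>1/2$. For fixed $s$, the inequality
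\[
9s\sqrt{\log d\,\log M}\le\varepsilon\log M+\frac{21s^2}{\varepsilon}\log d
\]
shows that every rate below $\beta$ is attained with a constant that is polynomial in $d$. Finally, the discrepancy of a rank-1 lattice is $\lesssim(\log M)^d/\rho(\bz,M)$, see \cite[Chapter~5]{Ni92}. So the lattices \eqref{eq:formula} have discrepancy $M^{-1+o(1)}$.

\section{Explicit multiple rank-1 lattices and error estimates}\label{sec:multiple}

Throughout this section, $\beta>1/2$. We treat two kinds of target spaces $Y$, each with its own exponent $\gamma$:
\[
Y=\Hm t\ \text{ with } 0\le t<\beta,\ \ \gamma:=\beta-t;
\qquad
Y=L_\infty(\T^d),\ \ \gamma:=\beta-\tfrac12 .
\]
Already for univariate functions, no method based on $M$ samples has a worst case error of smaller order than $M^{-\gamma}$.

The offset in \cite{KV19} comes from a passage through the Wiener algebra. A large Zaremba index makes this passage unnecessary.

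\begin{lemma}\label{lem:error}
Let $\Lambda=\Lambda_1\cup\dots\cup\Lambda_L$ have the reconstruction property \eqref{eq:reco} for $I=I_N$. Suppose that each $\Lambda_\ell$ has Zaremba index at least $N$. Then
\[
\|f-S_I^\Lambda f|Y\|\lesssim L\,N^{-\gamma}(\log2N)^{\frac{d-1}2}\,\|f|\Hm\beta\|.
\]
\end{lemma}

\begin{proof}
Let $\|f|\Hm\beta\|=1$. For $\bk\in I^{(\ell)}$, put
\[
\Gamma_{\ell,\bk}:=(\bk+\Lambda_\ell^\perp)\setminus\{\bk\},\qquad
\delta_{\ell,\bk}:=\sum_{\bk'\in\Gamma_{\ell,\bk}}\hat f_{\bk'} .
\]
For fixed $\ell$, the sets $\Gamma_{\ell,\bk}$ are pairwise disjoint subsets of $\Z^d\setminus I$. By \eqref{eq:alias}, the difference $\hat f^\Lambda_{\bk}-\hat f_{\bk}$ is a mean of some of the numbers $\delta_{\ell,\bk}$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:coset} give
\[
|\delta_{\ell,\bk}|^2\lesssim N^{-2\beta}(\log2N)^{d-1}\sum_{\bk'\in\Gamma_{\ell,\bk}}\omega(\bk')^{2\beta}|\hat f_{\bk'}|^2 .
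\]
Summing over $\bk$ and $\ell$, we obtain
\[
\sum_{\bk\in I}\omega(\bk)^{2t}|\hat f^\Lambda_{\bk}-\hat f_{\bk}|^2
\le N^{2t}\sum_{\ell=1}^L\sum_{\bk\in I^{(\ell)}}|\delta_{\ell,\bk}|^2
\lesssim L\,N^{-2(\beta-t)}(\log2N)^{d-1}.
\]
The frequencies outside $I$ contribute at most $N^{-2(\beta-t)}$ to the squared error. This settles the case $Y=\Hm t$.

For $Y=L_\infty(\T^d)$, the same disjointness bounds the error by $(1+L)\sum_{\bk\notin I}|\hat f_{\bk}|$, as in \cite[Lemma~3.1]{KV19}. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:coset} with $M=\rho=1$, this sum is $\lesssim N^{1/2-\beta}(\log2N)^{(d-1)/2}$.
\end{proof}

It remains to achieve the reconstruction property. A coset of a good dual lattice meets the hyperbolic cross in only a few points, as was observed and used in \cite{CDG25}. We separate these points by residues modulo a few primes, in the spirit of \cite{GIKV21}.

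\begin{theorem}\label{thm:multi}
Let $M_0$ be a power of two, and let $B\ge2$ and $N\ge1$ be integers with $(2B)^dN\le\rho(\bz,M_0)$. Put
\[
\nu:=\lfloor\log_BN\rfloor,\qquad R:=\binom{\nu+d-1}{d-1},\qquad L:=d(\nu+3)R,
\]
and $\bw:=(1,W,\dots,W^{d-1})$ with $W:=2N+1$. Let $p_1<\dots<p_L$ be the first $L$ primes greater than $B$. Then the lattices
\[
\Lambda_\ell:=\Lambda(p_\ell\bz+M_0\bw,\ p_\ell M_0),\qquad\ell=1,\dots,L,
\]
have Zaremba index at least $N$, and their union has the reconstruction property for $I_N$.
\end{theorem}

\begin{proof}
Each $p_\ell$ is odd. By the Chinese remainder theorem,
\[
\Lambda_\ell^\perp=\{\bh\in\Lambda(\bz,M_0)^\perp\colon\bh\cdot\bw\equiv0\pmod{p_\ell}\}.
\]
This proves the claim on the Zaremba index.

For $\bk\in I_N$, the integers $\lfloor\log_B\max(1,|k_j|)\rfloor$ have sum at most $\nu$. Hence $I_N$ is covered by the $R$ boxes
\[
\{\bk\colon|k_j|<B^{\nu_j+1}\text{ for all }j\},\qquad \nu_j\in\N_0,\quad \nu_1+\dots+\nu_d=\nu .
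\]
Two points of one box differ by a vector $\bh$ with $\omega(\bh)<(2B)^dB^\nu\le\rho(\bz,M_0)$. So every coset of $\Lambda(\bz,M_0)^\perp$ contains at most $R$ points of $I_N$.

Fix $\bk\in I_N$, and let $\bk'\ne\bk$ be a point of $I_N$ in the same coset. The components of $\bh:=\bk-\bk'$ have modulus at most $W-1$. Therefore
\[
0<|\bh\cdot\bw|<W^d\le(3N)^d<B^{d(\nu+3)},
\]
and fewer than $d(\nu+3)$ of the primes $p_\ell$ divide $\bh\cdot\bw$. There are at most $R-1$ points $\bk'$. Hence for some $\ell$, none of the differences $\bk-\bk'$ belongs to $\Lambda_\ell^\perp$, which means that $\bk\in I^{(\ell)}$.
\end{proof}

We now insert the lattices of Section~\ref{sec:single}. Below, $n$ is sufficiently large and $M$ is the sum of the sizes of the lattices used. We write $\mathrm{err}$ for the supremum of $\|f-S^\Lambda_{I_N}f|Y\|$ over the unit ball of $\Hm\beta$. The lattices and index sets do not depend on $\beta$ or $Y$.

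\begin{corollary}\label{cor:approx}
Let $d\ge2$ and $M_0=2^n$. Let $\bz$ be given by \eqref{eq:formula}, and let $\rho_0$ be the lower bound in \eqref{eq:main}. In (ii)--(iv), let $\Lambda$ be the multiple lattice of Theorem~\ref{thm:multi} with $N:=\lfloor\rho_0/(2B)^d\rfloor$.
\begin{enumerate}
\item[(i)] For the single lattice $\Lambda(\bz,M_0)$ and the largest integer $N$ with $2^dN^2<\rho_0$, we have $\mathrm{err}\lesssim M^{-\gamma/2}\,2^{C\sqrt{\log M}}$.
\item[(ii)] For $B=2$, we have $L\lesssim(\log M)^d$ and $\mathrm{err}\lesssim M^{-\gamma}\,2^{C\sqrt{\log M}}$.
\item[(iii)] For $B=2^{\lceil\varepsilon n\rceil}$ with $0<\varepsilon<1/(d+1)$, we have $L\le d(3+1/\varepsilon)^d$, independently of $M$, and $\mathrm{err}\lesssim M^{-\gamma(1-(d+1)\varepsilon)}$.
\item[(iv)] If $\bz$ and $\rho_0$ are taken from Theorem~\ref{thm:algo} instead, and $B=2$, then $\mathrm{err}\lesssim M^{-\gamma}(\log M)^C$.
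\end{enumerate}
The constant $C$ depends only on $d$ and $\gamma$.
\end{corollary}

\begin{proof}
(i) For $\bk,\bk'\in I_N$ we have $\omega(\bk-\bk')\le2^d\omega(\bk)\omega(\bk')<\rho_0$. So \eqref{eq:reco} holds with $L=1$, and Lemma~\ref{lem:error} applies.

In the other cases, Lemma~\ref{lem:error} applies by Theorem~\ref{thm:multi}. The prime $p_L$ is at most the $(B+L)$-th prime. Chebyshev's estimate thus gives
\[
M_0\le M\lesssim M_0\,L\,(B+L)\log(B+L).
\]

(ii) and (iv). Here $\nu\le n$, so that $L\lesssim n^d$ and $M\lesssim n^{2d+1}2^n$. Since $N\gtrsim\rho_0$, the assertions follow from \eqref{eq:main} and Theorem~\ref{thm:algo}, respectively.

(iii) Here $\nu\le1/\varepsilon$ and $R\le(\nu+1)^{d-1}$, which gives the bound on $L$. Moreover, $M\lesssim n\,2^{(1+\varepsilon)n}$ and $N\ge2^{(1-d\varepsilon)n-o(n)}$. The assertion follows from the strict inequality $(1-d\varepsilon)/(1+\varepsilon)>1-(d+1)\varepsilon$.
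\end{proof}

\begin{remark}
For $Y=\Hm t$, the exponent $\gamma/2$ in (i) is the best possible for a single rank-1 lattice \cite{BKUV17}. Parts (ii) and (iv) attain the optimal main rate $\gamma$. For the lattices constructed here, this confirms the conjecture of \cite{KV19} that the offset $1/2$ is unnecessary. Since $|I_N|\le RM_0$, the operator is computed in $M(\log M)^{\mathcal O(1)}$ operations.

The spaces $\mathcal H^{\alpha,\beta}(\T^d)$ of \cite{KV19} have the weights $\max(1,\|\bk\|_1)^\alpha\omega(\bk)^\beta$. Because $\max(1,\|\bk\|_1)\le d\,\omega(\bk)$, we have $\mathcal H^{\alpha,\beta}(\T^d)\hookrightarrow\Hm{\alpha+\beta}$ for $\alpha\le0$ and $\Hm r\hookrightarrow\mathcal H^{r,0}(\T^d)$ for $r\ge0$. Hence Corollary~\ref{cor:approx} gives the optimal main rate in all eight settings listed in the two introductory tables of \cite{KV19}.
\end{remark}

\begin{remark}
The results are asymptotic. The bound \eqref{eq:main} is nontrivial only for $\log M>81d^2\log d$, and we make no claim about lattice sizes used in practice, where component-by-component searches remain the method of choice. Three questions are left open. We do not know a closed formula that loses only a power of $\log M$, nor one for prime lattice sizes. We also do not know one that gives dimension-independent bounds in weighted spaces with polynomially decaying product weights.
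\end{remark}

\end{document}
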